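\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,microtype}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
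\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ad}{ad}

\title[Local rigidity of polar foliations]{Local rigidity of polar foliations\\ on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Polar foliation, symmetric space, hyperpolarity, Hermann action, isoparametric submanifold}

\begin{document}

\begin{abstract}
We classify the locally defined polar foliations of codimension at least two on compact irreducible symmetric spaces of rank at least two. An arbitrarily small piece of a leaf of positive dimension has flat sections and is locally invariant under a unique Hermann action. Generically it is the preimage of a Euclidean submanifold with flat normal bundle. If it is isoparametric, or if its codimension equals the rank, then it is an open part of an orbit. The proofs use neither completeness nor any classification.
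\end{abstract}

\maketitle

\section{Introduction}

The condition that defines a polar foliation is local: the leaves are equidistant and their normal spaces form an integrable distribution. In Euclidean spaces and spheres this condition is very flexible, since every submanifold with flat normal bundle occurs locally as a leaf. Rigidity appears there only when the foliation extends to the whole space. We show that compact irreducible symmetric spaces of higher rank behave differently. In codimension at least two, their rigidity is already present in a germ of a single leaf.

For global foliations on these spaces the picture was completed very recently. Lytchak proved that nontrivial polar foliations of codimension at least three have flat sections \cite[Theorem 1.1]{Lyt14}, and Kollross and Lytchak settled the case of polar actions \cite{KoLy13}. Wiesendorf then proved flatness in codimension two \cite[Theorem A]{Wie26}. By the theorems of Ewert \cite{Ewe98} and Christ \cite{Chr02}, the resulting foliations of codimension at least two are homogeneous, and Kollross's classification \cite{Kol02} identifies them as orbit foliations of Hermann actions. For rank one, see \cite{DMR26} and the references there. The higher-rank arguments depend on global objects: spherical buildings in \cite{Lyt14}, singular leaves and the dual foliation in \cite{Wie26}, and complete isoparametric submanifolds of Hilbert space in \cite{Chr02}.

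We call a connected immersed submanifold $L$ \emph{polar} if its normal bundle is flat and each normal space is the tangent space of a totally geodesic submanifold, called a section. It is \emph{hyperpolar} if the sections are flat. By \cite[Proposition 2.3]{HLO06}, $L$ is polar exactly when it is locally a leaf of a Riemannian foliation with integrable normal distribution. We assume neither completeness nor analyticity, and we impose no condition on the mean curvature.

Let $\fg$ be the Lie algebra of Killing fields of a symmetric space of compact type. The \emph{Hermann action} of an involution $\tau$ of $\fg$ is the action generated by the fixed algebra of $\tau$. Near a regular point, its orbits are the fibres of a Riemannian submersion onto an open subset of Euclidean space, which we call the local quotient map.

\begin{theoremA}
Let $M$ be a compact simply connected irreducible symmetric space of rank at least $2$. Let $L\subset M$ be a polar submanifold with $\dim L\geq1$ and $\codim L\geq2$. Then:
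\begin{enumerate}
\item $L$ is hyperpolar.
\item There is exactly one involution $\tau$ of $\fg$ such that all Killing fields fixed by $\tau$ are tangent to $L$.
\item The points of $L$ that are regular for the Hermann action of $\tau$ form an open dense subset of $L$. Near each of them, $L$ is the preimage under the local quotient map of a Euclidean submanifold with flat normal bundle.
\end{enumerate}
Conversely, for every Hermann action all such preimages are polar.
\end{theoremA}

Part (1) contains the hyperpolarity theorems of \cite{Lyt14,KoLy13,Wie26} and removes their global hypotheses. Parts (2) and (3) show that the only local freedom is the one inherited from Euclidean space. This freedom disappears in two natural situations. Following Heintze, Liu and Olmos \cite{HLO06}, a polar submanifold is \emph{isoparametric} if its nearby parallel submanifolds have constant mean curvature in radial directions.

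\begin{theoremB}
In the situation of Theorem~A, suppose that $L$ is isoparametric or that $\codim L\geq\rk M$. Then $L$ is an open subset of a regular orbit of a Hermann action.
\end{theoremB}

Thus local isoparametric submanifolds of codimension at least two in $M$ extend to compact homogeneous ones. In rank two, every local polar foliation of codimension two is locally homogeneous. Submanifolds whose sections are maximal flats were studied by Koike \cite{Koi13}, who derived constancy of the principal curvatures from completeness, curvature-adaptedness and further assumptions.

The first part of Theorem~A is a special case of a splitting theorem that does not require irreducibility. It is the local form of \cite[Theorem 1.2]{Lyt14} and \cite[Corollary 5.3]{Wie26}.

\begin{theoremC}
Let $L$ be a polar submanifold of a simply connected symmetric space $M$ of nonnegative curvature. Then $M=M_0\times M_1\times\dots\times M_q$, with $M_1,\dots,M_q$ compact and irreducible, in such a way that $L$ is locally a product of polar submanifolds $L_i\subset M_i$. The factor $L_0$ is hyperpolar, and for $i\geq1$ either $L_i$ is a point or $M_i$ has rank one.
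\end{theoremC}

We outline the proofs. Tangent vectors of $M$ are regarded as infinitesimal transvections, hence as elements of $\fg$. On a curved factor of a section, Whitehead's lemma shows that the holonomy Jacobi fields are restrictions of Killing fields. This lets us apply Wiesendorf's Ricci-equation argument \cite[Proposition 4.1]{Wie26} locally and in any codimension. We combine it with Wilking's decomposition of Jacobi fields \cite{Wil07} and a symmetric operator attached to each focal point. The outcome is that the curved factor lies in a de Rham factor which it fills or which has rank one.

When the sections are flat, the normal spaces form a family of abelian subspaces of $\fg$. The derivative of this Gauss map spans a subspace $W$ of the sum of the nonzero weight spaces. The Maurer--Cartan equation shows that $W$ is closed under brackets between nonproportional weights. In codimension at least two there are enough such brackets to make $W$ part of the fixed algebra of an involution. One more differentiation shows that this involution is constant along $L$. This step is similar in spirit to the rigidity of flag manifolds in Tanaka theory \cite{Yam93}, but uses no result from that theory.

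For foliations we obtain the following.

\begin{corollary}\label{cor-foliations}
Let $M$ be as in Theorem~A.
\begin{enumerate}
\item Let $\F$ be a Riemannian foliation with integrable normal distribution on a connected open subset of $M$, with $\dim\F\geq1$ and $\codim\F\geq2$. Then the Killing fields of a single Hermann action are tangent to all leaves of $\F$.
\item Every polar singular Riemannian foliation on $M$ of codimension at least two, other than the foliation by points, is the orbit foliation of a Hermann action.
\end{enumerate}
\end{corollary}

The second statement also follows by combining \cite{Lyt14,Wie26,Ewe98,Chr02,Kol02}. What is new here is a direct proof without buildings, Hilbert spaces or case distinctions. The hypotheses of Theorems~A and~B are discussed in Remark~\ref{rem-sharp}.

Section~\ref{sec-prelim} fixes conventions, and Section~\ref{sec-curved} proves Theorem~C. Section~\ref{sec-gauss} studies the Gauss map of a hyperpolar submanifold. Section~\ref{sec-involution} constructs the involution at a generic point. Section~\ref{sec-rigidity} proves that it is constant and derives Theorems~A and~B.

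\section{Polar submanifolds and Killing fields}\label{sec-prelim}

\subsection{Conventions}

Let $M$ be a simply connected symmetric space of nonnegative curvature, and let $\fg$ be the Lie algebra of its transvection group. A point $p$ determines an involution $\sigma_p$ of $\fg$ with eigenspace decomposition $\fg=\fk_p\oplus\fp_p$, where $\fk_p=[\fp_p,\fp_p]$ is the isotropy algebra. We identify $T_pM$ with $\fp_p$ and give $\fg$ the invariant inner product that induces the metric and makes this decomposition orthogonal. The index $p$ is omitted when the point is fixed. If $M$ is compact and irreducible, the inner product is a negative multiple of the Killing form, and the only $\sigma$-invariant ideals of $\fg$ are $0$ and $\fg$.

The curvature tensor is $R(u,v)w=-[[u,v],w]$, and parallel transport along the geodesic $\exp(tv)p$ is $e^{t\ad v}$. Consequently a vector field $y$, viewed as a $\fg$-valued function, satisfies $dy(x)=\nabla_xy+[x,y]$. In a parallel frame along this geodesic, the Killing field $X\in\fg$ is the Jacobi field
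\begin{equation}\label{eq-killing}
J_X(t)=\text{the $\fp$-component of }e^{-t\ad v}X.
\end{equation}

The normal spaces of a polar submanifold $L$ are Lie triple systems, and $L$ is hyperpolar when they are abelian. Every normal vector extends locally to a parallel normal field, which we denote by the same letter. With $A_vx=-(\nabla_xv)^T$, such a field satisfies
\begin{equation}\label{eq-dv}
dv(x)=[x,v]-A_vx.
\end{equation}
Since the normal bundle is flat, the Ricci equation reads
\begin{equation}\label{eq-ricci}
[A_v,A_w]=\ad[v,w]\quad\text{on }T_pL.
\end{equation}

\subsection{Two standard tools}

\begin{lemma}\label{lem-ideal}
In a Lie algebra with an invariant inner product, let $\fe$ be the orthogonal complement of a subalgebra $\fb$. Then $\fe+[\fe,\fe]$ is an ideal.
\end{lemma}

\begin{proof}
We have $[\fb,\fe]\subset\fe$, so the subspace is invariant under $\fb$. It is invariant under $\fe$ because $[\fe,\fb+\fe]\subset\fe+[\fe,\fe]$.
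\end{proof}

The second tool is due to Wilking \cite[Corollary 10]{Wil07}. Consider a complete geodesic in a nonnegatively curved manifold $M$, and a space of normal Jacobi fields along it of dimension $\dim M-1$ with self-adjoint Riccati operator. Then this space is spanned by its parallel fields and its fields that vanish somewhere.

\subsection{Hermann actions}\label{sub-hermann}

Let $M$ be of compact type, and let $\tau$ be an involution of $\fg$ with fixed algebra $\fh$ and $(-1)$-eigenspace $\fq$. The connected group $H$ of isometries with Lie algebra $\fh$ is compact, and the normal space of $Hp$ at $p$ is $\fp_p\cap\fq$. A point is \emph{regular} if its orbit has maximal dimension. The regular points form an open dense set.

The action of $H$ is hyperpolar \cite{Her60,HPTT95}. In particular, $\fb=\fp_p\cap\fq$ is abelian when $p$ is regular. Near such a point there is a Riemannian submersion $\varpi$ onto a neighbourhood of $0$ in $\fb$ with $\varpi(\exp(b)p)=b$. Its fibres are open parts of orbits, and its horizontal distribution is integrable.

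For a submanifold $N\subset\fb$, the normal spaces of $\varpi^{-1}(N)$ are horizontal and therefore abelian. Since the O'Neill tensor vanishes, horizontal lifts of parallel normal fields of $N$ are parallel, and $\varpi^{-1}(N)$ has flat normal bundle if and only if $N$ does \cite[proof of Proposition 3.2]{HLO06}. This proves the converse statement in Theorem~A.

\section{Sections with a curved factor}\label{sec-curved}

In this section we prove Theorem~C. We first represent the shape operators in the directions of a curved factor by Killing fields. We then determine the kernels of the corresponding Jacobi operators. Finally, we use the focal points to show that the common part of these kernels splits off.

Let $L$ be polar, fix $x\in T_pL$, and put $Bv=-A_vx$. For parallel normal fields $u,v,w$, the identity $\nabla R=0$ gives
\[
\nabla_x\bigl(R(u,v)w\bigr)=R(Bu,v)w+R(u,Bv)w+R(u,v)Bw.
\]
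The right-hand side is tangent to $L$, by the symmetries of $R$ and because $\nu_pL$ is a Lie triple system. Hence the normal field $R(u,v)w$ is parallel, and
\begin{equation}\label{eq-cocycle}
B[[u,v],w]=[[Bu,v],w]+[[u,Bv],w]+[[u,v],Bw].
\end{equation}

The triple system $\nu_pL$ is the orthogonal sum of an abelian factor and of irreducible nonabelian factors, and distinct factors commute. Let $\fs$ be one of the nonabelian factors. Then $\fl=\fs\oplus[\fs,\fs]$ is semisimple, and its only $\sigma$-invariant ideals are $0$ and $\fl$. Let $\fd$ be the centralizer of $\fl$ in $\fg$, and put
\[
\fn=(\fl\oplus\fd)^\perp,\qquad D=\fd\cap\fp,\qquad E=\fn\cap\fp.
\]
Thus $\fp=\fs\oplus D\oplus E$, and $\fn$ is invariant under $\fl$ and $\fd$. The other factors of $\nu_pL$ lie in $D$, so $E\subset T_pL$.

\subsection{Shape operators as brackets}

\begin{lemma}\label{lem-inner}
For each $x\in T_pL$ there is a unique $Z_x\in\fn\cap\fk$ with $A_vx=[v,Z_x]$ for all $v\in\fs$. The space $\Lambda=\{x+Z_x\mid x\in E\}\subset\fn$ satisfies
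\begin{equation}\label{eq-isotropic}
\ip{[X,Y]}{Y'}=0\quad\text{for all }X\in\fl\text{ and }Y,Y'\in\Lambda.
\end{equation}
\end{lemma}

\begin{proof}
Extend $B|_\fs$ to $\fl$ by $B[u,v]=[Bu,v]+[u,Bv]$. This is well defined. Indeed, if $\sum[u_i,v_i]=0$, then $\sum([Bu_i,v_i]+[u_i,Bv_i])$ lies in $\fd$ by \eqref{eq-cocycle}, and it also lies in $[\fg,\fl]=\fd^\perp$.

The rule $B[X,Y]=[BX,Y]+[X,BY]$ now holds for $X\in\fs$ and all $Y\in\fl$. By the Jacobi identity, the elements $X$ with this property form a subalgebra. Hence $B\colon\fl\to\fg$ is a derivation, and Whitehead's first lemma gives $B=\ad Z|_\fl$ for some $Z\in\fg$. Since $B\fs\subset\fp$, the $\fp$-component of $Z$ commutes with $\fs$. We may therefore take $Z\in\fk\cap\fd^\perp$, and this determines $Z$. For $v,w\in\fs$ we have $\ip{Z}{[v,w]}=-\ip{A_vx}{w}=0$, so $Z\in\fn$.

For $x,y\in E$ and $v,w\in\fs$, self-adjointness of the shape operators gives
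\[
\ip{[v,x+Z_x]}{y+Z_y}=-\ip{x}{A_vy}+\ip{A_vx}{y}=0.
\]
Moreover,
\[
\ip{[[v,w],Z_x]}{Z_y}=-\ip{A_wx}{A_vy}+\ip{A_vx}{A_wy}=-\ip{[A_v,A_w]x}{y}.
\]
By \eqref{eq-ricci} this cancels $\ip{[[v,w],x]}{y}$, which proves \eqref{eq-isotropic}.
\end{proof}

Condition \eqref{eq-isotropic} has the same form as Gorodski's criterion for polar actions \cite{Gor04}, although $\Lambda$ does not come from a group. The next proof adapts \cite[Lemma 3.1 and Proposition 4.1]{Wie26}; see also \cite[Lemma 4.2]{LR22}. Lemma~\ref{lem-inner} takes the place of the periodicity used there.

\begin{lemma}\label{lem-injective}
For every nonzero $v\in\fs$, the map $\ad v$ is injective on $E$.
\end{lemma}

\begin{proof}
Let $x\in E$ satisfy $[v,x]=0$. Then $\ip{A_vx}{y}=\ip{x}{[v,Z_y]}=0$ for all $y\in T_pL$, so $A_vx=0$.

Let $w\in\fs$ be an eigenvector of $-(\ad v)^2$ with eigenvalue $\mu>0$. Put $T=[v,w]$, so that $[T,v]=\mu w$. The preceding observation applies to the commuting vectors $e^{t\ad T}v\in\fs$ and $e^{t\ad T}x\in E$. Differentiation at $t=0$ gives $\mu A_wx+A_v[T,x]=0$. Using \eqref{eq-ricci}, we find
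\[
|[T,x]|^2=\ip{[A_v,A_w]x}{[T,x]}=\ip{A_wx}{A_v[T,x]}=-\mu|A_wx|^2.
\]
Thus $x$ commutes with $T$, and hence also with $w=\mu^{-1}[T,v]$.

These elements $w$ and $T$ span $[v,\fl]$, the orthogonal complement in $\fl$ of the centralizer of $v$. By Lemma~\ref{lem-ideal}, the subalgebra they generate is a nonzero $\sigma$-invariant ideal of $\fl$, so it equals $\fl$. Therefore $x\in\fd\cap\fn=0$.
\end{proof}

\subsection{Focal points and the splitting}

\begin{proposition}\label{prop-factor}
The space $\fs\oplus E$ is the tangent space of an irreducible de Rham factor of $M$. If $E\ne0$, this factor has rank one.
\end{proposition}

\begin{proof}
The main point is to prove $[D,\Lambda]=0$. Choose linearly independent unit vectors $v,w\in\fs$. The Jacobi fields \eqref{eq-killing} with $X\in\Lambda$ take values in $E$, and their initial data are $(x,-A_vx)$ with $x\in E$. Add to them the Jacobi fields orthogonal to $E\oplus\R v$ that vanish at $t=0$. The resulting family satisfies the hypotheses of Wilking's theorem. By Lemma~\ref{lem-injective}, no nonzero Jacobi field with values in $E$ is parallel. Projecting to $E$, we conclude that $\Lambda$ is spanned by the subspaces $\{X\in\Lambda\mid J_X(t)=0\}$, $t\in\R$.

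Fix $t$, and put $\Lambda'=e^{-t\ad v}\Lambda$ and $\Lambda_0=\Lambda'\cap\fk$. Since $e^{t\ad v}$ fixes $D$ pointwise, it suffices to prove $[D,\Lambda_0]=0$. The space $\Lambda'\subset\fn$ still satisfies \eqref{eq-isotropic} and has the same dimension as $E$. Hence the space $E_0$ of vectors in $E$ orthogonal to $\Lambda'$ has the same dimension as $\Lambda_0$. By \eqref{eq-isotropic}, both $\ad v$ and $\ad w$ map $\Lambda_0$ into $E_0$. If $Z\in\Lambda_0$ commutes with $v$, then $Z=e^{t\ad v}Z\in\Lambda\cap\fk=0$. So $\ad v\colon\Lambda_0\to E_0$ is bijective.

The endomorphism $\ad w\circ(\ad v)^{-1}$ of $E_0$ is symmetric, because
\[
\ip{[w,Z]}{[v,Z']}-\ip{[v,Z]}{[w,Z']}=-\ip{[[v,w],Z]}{Z'}=0
\]
for $Z,Z'\in\Lambda_0$. Consequently $\Lambda_0$ is spanned by elements $Z$ that commute with $w-cv$ for some $c\in\R$ depending on $Z$. For such a $Z$ and $y\in D$, the vector $[y,Z]$ lies in $E$ and commutes with $w-cv\ne0$. It vanishes by Lemma~\ref{lem-injective}. This proves $[D,\Lambda]=0$.

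Taking $\fk$-components gives $[D,E]=0$. Thus $\fp$ is the orthogonal sum of the commuting subspaces $D$ and $\fs\oplus E$. Both are then invariant under $\fk=[\fp,\fp]$, so they define a product decomposition of $M$. If $E=0$, the second factor is irreducible by the choice of $\fs$.

Suppose that $E\ne0$. If $\fs$ contained an abelian plane, a weight of this plane on $\fn$ would vanish on some nonzero vector, contrary to Lemma~\ref{lem-injective}. Hence $\fs$ has rank one. By the same lemma, the centralizer of $v$ in $\fs\oplus E$ is $\R v$. The factor therefore has rank one, and in particular it is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $\fs_1,\dots,\fs_q$ be the nonabelian factors of $\nu_pL$, and let $M_1,\dots,M_q$ be the de Rham factors given by Proposition~\ref{prop-factor}. Every factor of $\nu_pL$ other than $\fs_i$ commutes with $\fs_i$ and is therefore orthogonal to $M_i$. Hence the $M_i$ are distinct, and the abelian factor is tangent to the product $M_0$ of the remaining de Rham factors.

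Normal parallel transport preserves the triple product, and thus the decomposition of the normal space. By continuity, the factors $M_i$ do not depend on $p$. The normal spaces of $L$, and hence its tangent spaces, split along $M_0\times\dots\times M_q$. The projection of $L$ to $M_i$ thus has constant rank, with local image $L_i$, and $L$ is locally the product of the $L_i$. Their normal bundles are flat, with fibres the factors of $\nu_pL$. The remaining assertions follow from Proposition~\ref{prop-factor}.
\end{proof}

Theorem~A(1) follows immediately.

\section{The Gauss map of a hyperpolar submanifold}\label{sec-gauss}

From now on, $M$ and $L$ satisfy the hypotheses of Theorem~A. The normal spaces are abelian subspaces of $\fg$ of dimension at least two, and the shape operators commute by \eqref{eq-ricci}. We describe how these subspaces move, grouping their weights by the lines they span.

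\subsection{Weights and lines}\label{sub-weights}

Fix $p\in L$ and put $\fa=\nu_pL$. Let $\fg_\lambda\subset\fg^\C$ be the subspace on which $\ad v=i\lambda(v)$ for all $v\in\fa$. Let $\fz$ be the centralizer of $\fa$ in $\fg$, and put $\fm=\fz^\perp$. For a line $\ell$ through the origin of $\fa^*$, define
\[
\fm_\ell=\fg\cap\bigoplus_{0\ne\lambda\in\ell}\fg_\lambda,\qquad
\fm^\ell=\bigoplus_{\ell'\ne\ell}\fm_{\ell'},\qquad
\ell^0=\bigcap_{\lambda\in\ell}\ker\lambda.
\]
These spaces $\fm_\ell$ and $\fm^\ell$ are invariant under $\sigma$ and $\fz$. We write $\pi_\fz,\pi_\fm,\pi_\ell$ for the orthogonal projections onto $\fz,\fm,\fm_\ell$. Addition of weights gives
\begin{equation}\label{eq-brackets}
[\fm_\ell,\fm_\ell]\subset\fz\oplus\fm_\ell,\qquad
[\fm_\ell,\fm_{\ell'}]\subset\fm^\ell\cap\fm^{\ell'}\quad(\ell\ne\ell').
\end{equation}

Choose $v_0\in\fa$ on which no nonzero weight vanishes. Let $J$ be the orthogonal complex structure on $\fm$ that acts on $\fg_\lambda$ as $i\operatorname{sign}\lambda(v_0)$. It is a real polynomial in $\ad v_0$. Hence it preserves each $\fm_\ell$ and commutes with $\ad\fz$. Also $\ip{[v_0,X]}{JX}>0$ for $0\ne X\in\fm$.

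The assumption on the codimension enters through the following lemma.

\begin{lemma}\label{lem-generate}
For every line $\ell$ we have $\fg=\fm^\ell+[\fm^\ell,\fm^\ell]$. In particular, only $0$ commutes with $\fm^\ell$, and $\fm$ is spanned by $\fm^\ell$ and the brackets $[\fm_{\ell'},\fm_{\ell''}]$ with $\ell,\ell',\ell''$ pairwise distinct.
\end{lemma}

\begin{proof}
Since $\dim\fa\geq2$, the space $\ell^0$ is nonzero. The orthogonal complement of its centralizer is $\fm^\ell$. By Lemma~\ref{lem-ideal}, $\fm^\ell+[\fm^\ell,\fm^\ell]$ is a nonzero $\sigma$-invariant ideal, so it equals $\fg$. The other claims follow from \eqref{eq-brackets} and the triviality of the centre.
\end{proof}

\subsection{The first derivative}

Differentiating $[v,v_0]=0$ along $x\in T_pL$ gives $[dv(x),v_0]=[dv_0(x),v]$. Since $\ad v_0$ is invertible on $\fm$, there is a unique linear map $\theta\colon T_pL\to\fm$ such that
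\begin{equation}\label{eq-theta}
dv(x)=[\theta x,v]+\beta_v(x),\qquad\beta_v(x)\in\fz,
\end{equation}
for all $v\in\fa$. Comparison with \eqref{eq-dv} shows that
\begin{equation}\label{eq-theta-parts}
\theta x=\pi_\fm x+Z_x,\qquad A_vx=[v,Z_x]-\beta_v(x),
\end{equation}
where now $Z_x\in\fm\cap\fk$. We have $T_pL=V_0\oplus V$, where $V_0=\fz\cap T_pL$ and $V=\fm\cap\fp$, and $\beta_v$ takes values in $V_0$. Put
\[
V_\ell=\fm_\ell\cap\fp,\qquad
U_\ell=\operatorname{span}\{\beta_v(x)\mid v\in\fa,\ x\in V_\ell\}\subset V_0.
\]

\begin{lemma}\label{lem-first}
At every point of $L$ the following hold.
\begin{enumerate}
\item The spaces $U_\ell$ are mutually orthogonal. The map $\theta$ sends $V_\ell\oplus U_\ell$ into $\fm_\ell$ and vanishes on the orthogonal complement of $\bigoplus U_\ell$ in $V_0$.
\item We have $\ip{[v,\theta x]}{\theta y}=0$ for $v\in\fa$ and $x,y\in V$. Moreover, $\fm_\ell=\theta(V_\ell)\oplus J\theta(V_\ell)$.
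\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in V_\ell$ and $v\in\ell^0$. Then $[v,x]=0$ and $x\perp\fz$, so $\ip{A_vx}{y}=\ip{x}{A_vy}=0$ for all $y\in T_pL$ by \eqref{eq-theta-parts}. Thus $A_vx=0$ and $dv(x)=0$. It follows that $\theta x$ commutes with $\ell^0$, that is, $\theta x\in\fm_\ell$.

Now let $x\in V_\ell$ and $y\in V_{\ell'}$ with $\ell\ne\ell'$. The vector $\beta_v(x)$ depends only on $v$ modulo $\ell^0$, and $\beta_w(y)$ depends only on $w$ modulo $\ell'^0$. Since $\ell^0+\ell'^0=\fa$, we may assume $v\in\ell'^0$ and $w\in\ell^0$. The $\fm$-components of $A_vx$ and $A_wy$ lie in $\fm_\ell$ and $\fm_{\ell'}$, respectively. As the shape operators commute,
\[
\ip{\beta_v(x)}{\beta_w(y)}=\ip{A_vx}{A_wy}=\ip{A_wx}{A_vy}=0.
\]
Hence $U_\ell\perp U_{\ell'}$. For $z\in V_0$ and $x\in V_\ell$ we have
\[
\ip{[v,\theta z]}{x}=\ip{A_vz}{x}=-\ip{z}{\beta_v(x)}.
\]
Since $\theta z\in\fk$, this shows that $\pi_\ell\theta z=0$ whenever $z\perp U_\ell$. This proves (1).

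For $x,y\in V$, we have $\ip{[v,\theta x]}{\theta y}=-\ip{x}{A_vy}+\ip{A_vx}{y}=0$. Taking $v=v_0$, we see that $\theta(V_\ell)\cap J\theta(V_\ell)=0$. The map $\theta$ is injective on $V_\ell$. Finally, $\dim\fm_\ell=2\dim V_\ell$, because $\ad v_0$ interchanges $V_\ell$ and $\fm_\ell\cap\fk$.
\end{proof}

Put $W=\theta(T_pL)$. By the lemma, $W$ is the direct sum of the spaces $W_\ell=W\cap\fm_\ell$, and $W_\ell+JW_\ell=\fm_\ell$.

\subsection{The Maurer--Cartan equation}

Locally, we regard the weights as linear forms on the fixed space of parallel normal fields. The number of distinct weights is lower semicontinuous and bounded, so it is locally constant on an open dense set. There the weights are smooth functions, the weight spaces form smooth bundles, and $\theta$ is smooth. On a smaller open dense set, the proportionality relations among the weights are locally constant. On a still smaller open dense set $L^\circ$, so are the ranks of the maps $\pi_\ell\theta$. Thus the $\fm_\ell$ and $W_\ell$ form smooth bundles near each point of $L^\circ$.

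Let $2n$ be the number of nonzero weights at $p$. Let $\fc$ be the space of elements of $\fg$ that commute with $\fz$ and act as a scalar on each $\fg_\lambda$. These scalars are imaginary and change sign with $\lambda$. Hence $\dim\fc\leq n$, and clearly $\fa\subset\fc$.

\begin{proposition}\label{prop-second}
At every $p\in L^\circ$, all $\beta_v(x)$ lie in $\fc$. Moreover,
\begin{equation}\label{eq-closed}
\dim W<\tfrac12\dim\fm+n\quad\text{and}\quad
[W_\ell,W_{\ell'}]\subset W\ \text{ for }\ell\ne\ell'.
\end{equation}
\end{proposition}

\begin{proof}
Consider the connection $\widetilde\nabla=d-\ad\theta$ on the trivial bundle $L^\circ\times\fg^\C$. It acts by derivations of the bracket, and $\widetilde\nabla_xv=\beta_v(x)$ by \eqref{eq-theta}. Let $X$ be a local section of $\fg_\lambda$, where $\lambda=0$ is allowed. Differentiating $[v,X]=i\lambda(v)X$ gives
\[
\bigl(\ad v-i\lambda(v)\bigr)\widetilde\nabla_xX
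=i\,d\bigl(\lambda(v)\bigr)(x)\,X-[\beta_v(x),X].
\]
The right-hand side lies in $\fg_\lambda$, and the left-hand side lies in the sum of the other weight spaces. So both vanish for all $v$. This shows that $\widetilde\nabla$ preserves the weight spaces and that $\beta_v(x)\in\fc$. The spaces $U_\ell$ are therefore mutually orthogonal subspaces of $\fc\cap\fa^\perp$. Lemma~\ref{lem-first} now gives
\[
\dim W\leq\dim V+\sum\dim U_\ell\leq\tfrac12\dim\fm+n-\dim\fa.
\]

The curvature of $\widetilde\nabla$ is $\ad\Omega(x,y)$, where $\Omega(x,y)=[\theta x,\theta y]-d\theta(x,y)$. It preserves the weight spaces, so it commutes with $\ad\fa$. Hence $\Omega(x,y)\in\fz$. For vector fields $x,y$ on $L^\circ$ with Lie bracket $\mathcal L_xy$, this says that
\[
\theta(\mathcal L_xy)\equiv[\theta x,\theta y]+\widetilde\nabla_x(\theta y)-\widetilde\nabla_y(\theta x)\pmod{\fz}.
\]
Choose $x$ and $y$ so that $\theta x$ and $\theta y$ are prescribed local sections of $W_\ell$ and $W_{\ell'}$, with $\ell\ne\ell'$. The last two terms then lie in $\fm_{\ell'}$ and $\fm_\ell$. For every third line $\ell''$ we obtain
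\[
\pi_{\ell''}[\theta x,\theta y]=\pi_{\ell''}\theta(\mathcal L_xy)\in W_{\ell''}.
\]
By \eqref{eq-brackets}, the bracket has no other components.
\end{proof}

\section{Recognition of the involution}\label{sec-involution}

We fix $p\in L^\circ$ and show that \eqref{eq-closed} determines an involution of $\fg$. The argument is algebraic and has two stages. We first prove that $W$ is a real form of $(\fm,J)$. We then extend the conjugation with respect to this real form from $\fm$ to $\fg$.

Both stages rely on the compatibility of $J$ with brackets. Let $\ell,\ell',\ell''$ be pairwise distinct lines. For $X\in\fm_\ell$ and $Y\in\fm_{\ell'}$, we claim that
\begin{equation}\label{eq-signs}
\pi_{\ell''}[JX,Y]=\pm J\pi_{\ell''}[X,Y],\qquad
\pi_{\ell''}[X,JY]=\pm J\pi_{\ell''}[X,Y],
\end{equation}
with signs that depend only on the three lines. Indeed, the pairs $(\lambda,\lambda')\in\ell\times\ell'$ with $\lambda+\lambda'\in\ell''$ form a space of dimension at most one. So the signs of $\lambda(v_0)$ and $\lambda'(v_0)$ relative to that of $(\lambda+\lambda')(v_0)$ are the same for all pairs of weights that contribute. From \eqref{eq-closed} and \eqref{eq-signs} we get
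\begin{equation}\label{eq-grading}
[W_\ell,W_{\ell'}]+[JW_\ell,JW_{\ell'}]\subset W,\qquad
[W_\ell,JW_{\ell'}]\subset JW\qquad(\ell\ne\ell').
\end{equation}

\begin{lemma}\label{lem-real}
We have $\fm=W\oplus JW$ and $W=\theta(V)$.
\end{lemma}

\begin{proof}
Put $C_\ell=W_\ell\cap JW_\ell$, and let $C'_\ell$ be its orthogonal complement in $\fm_\ell$. Write $C$ and $C'$ for the sums of these spaces over all lines. Let $\ell\ne\ell'$. Since $\fm_{\ell'}=W_{\ell'}+JW_{\ell'}$, the relations \eqref{eq-grading} give $[C_\ell,\fm_{\ell'}]\subset C$. Thus $\ad\fm_{\ell'}$ preserves both $\fm^{\ell'}$ and $C\cap\fm^{\ell'}$. By skew-symmetry, $[C'_\ell,\fm_{\ell'}]\subset C'$. In particular,
\begin{equation}\label{eq-commute}
[C_\ell,C'_{\ell'}]\subset C\cap C'=0\qquad(\ell\ne\ell').
\end{equation}

By Lemma~\ref{lem-generate} and \eqref{eq-commute}, the space $\fm_\ell$ is spanned by the subspaces $\pi_\ell[C_{\ell'},C_{\ell''}]\subset C_\ell$ and $\pi_\ell[C'_{\ell'},C'_{\ell''}]\subset C'_\ell$, with $\ell,\ell',\ell''$ pairwise distinct. The subspaces of the first kind therefore span $C_\ell$. Let $X_1\in C_{\ell'}$, $X_2\in C_{\ell''}$ and $Y\in C'_\ell$. By \eqref{eq-commute}, $Y$ commutes with $[X_1,X_2]\in C$ and with its components outside $\fm_\ell$. Hence $Y$ commutes with $\pi_\ell[X_1,X_2]$. This proves $[C,C']=0$.

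As $\fm$ generates $\fg$, the subalgebras generated by $C$ and $C'$ are commuting ideals. They are orthogonal, so the ideal $\fj$ generated by $C$ satisfies $\fj\cap\fm=C$. Suppose that $C\ne0$. Then $\fj+\sigma\fj=\fg$. Both $\sigma$ and complex conjugation interchange $\fg_\lambda$ and $\fg_{-\lambda}$, so $\fj^\C$ meets every weight space of a nonzero weight nontrivially. Hence $\dim C\geq2n$. But $\dim C=2\dim W-\dim\fm<2n$ by \eqref{eq-closed}, a contradiction. Thus $C=0$, and $W=\theta(V)$ by dimension.
\end{proof}

Define $\tau$ on $\fm$ to be $1$ on $W$ and $-1$ on $JW$. It preserves each $\fm_\ell$, and \eqref{eq-grading} becomes
\begin{equation}\label{eq-partial}
\tau[X,Y]=[\tau X,\tau Y]\quad\text{for }X\in\fm_\ell,\ Y\in\fm_{\ell'},\ \ell\ne\ell'.
\end{equation}

\begin{proposition}\label{prop-involution}
The map $\tau$ extends to an involutive automorphism of $\fg$. It satisfies $\tau v=-v$ and $\tau\,dv(x)=-dv(x)$ for all $v\in\nu_pL$ and $x\in T_pL$.
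\end{proposition}

\begin{proof}
Fix $\ell$, and for $X,Y\in\fm$ put
\[
\delta(X,Y)=\pi_\ell[\tau X,\tau Y]-\tau\pi_\ell[X,Y].
\]
By \eqref{eq-brackets} and \eqref{eq-partial}, $\delta$ vanishes if one argument lies in $\fm^\ell$. Let $Y\in\fm_\ell$, $X_1\in\fm_{\ell'}$ and $X_2\in\fm_{\ell''}$, where the three lines are distinct. The Jacobi identity and \eqref{eq-partial} give
\[
\delta([X_1,X_2],Y)=\delta([X_1,Y],X_2)+\delta(X_1,[X_2,Y])=0.
\]
Hence $\delta=0$ by Lemma~\ref{lem-generate}. Thus $\tau$ respects the $\fm$-component of every bracket of elements of $\fm$.

Next let $X,Y\in\fm_\ell$, and put $Z=\pi_\fz[X,Y]$ and $Z'=\pi_\fz[\tau X,\tau Y]$. We have
\[
\ad Z=[\ad X,\ad Y]-\ad\pi_\ell[X,Y],
\]
and the operators on the right preserve $\fm^\ell$. By \eqref{eq-partial} and the previous paragraph,
\begin{equation}\label{eq-intertwine}
\tau[Z,T]=[Z',\tau T]
\end{equation}
holds for $T\in\fm^\ell$. Since $\ad Z$ and $\ad Z'$ are derivations preserving the spaces $\fm_{\ell'}$, equation \eqref{eq-partial} extends this to $T=[X_1,X_2]$ with $X_1,X_2$ as above. So \eqref{eq-intertwine} holds on all of $\fm$.

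By Lemma~\ref{lem-generate}, such elements $Z$ span $\fz$, and $\fz$ acts faithfully on $\fm$. For every $Z\in\fz$ there is therefore a unique $\tau Z\in\fz$ with $\ad(\tau Z)=\tau\circ\ad Z\circ\tau$ on $\fm$. The extended map is linear and involutive. We have shown that it preserves the brackets $[\fm,\fm]$ and $[\fz,\fm]$. By faithfulness, it also preserves $[\fz,\fz]$.

Being an automorphism, $\tau$ is orthogonal, so $JW$ is the orthogonal complement of $W$ in $\fm$. For $v\in\fa$, Lemmas~\ref{lem-first}(2) and~\ref{lem-real} give $[v,W]\subset JW$, and then $[v,JW]=J[v,W]\subset W$. Thus $\ad v$ anticommutes with $\tau$ on $\fm$, which means that $\tau v=-v$. Consequently $\tau\fg_\lambda=\fg_{-\lambda}$, and so $\tau=-1$ on $\fc$. Finally, $dv(x)\in JW+\fc$ by \eqref{eq-theta} and Proposition~\ref{prop-second}.
\end{proof}

\section{Rigidity along the submanifold}\label{sec-rigidity}

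We have attached an involution to each point of $L^\circ$. We now show that it is the same at all points, including those outside $L^\circ$. We then study the quotient of $L$ by the resulting Hermann action.

\subsection{Constancy of the involution}

\begin{proposition}\label{prop-constant}
There is exactly one automorphism $\tau$ of $\fg$ that equals $-1$ on $\nu_pL$ for all $p\in L$. It is an involution.
\end{proposition}

\begin{proof}
For any $p\in L$, let $Q_p$ be the span of all $v$ and $dv(x)$ with $v\in\nu_pL$ and $x\in T_pL$. The subalgebra generated by $Q_p$ is invariant under $\ad v_0$. It is therefore invariant under $\pi_\fm$ and $J\pi_\fm$, and by \eqref{eq-theta} it contains $W$. So it contains $W+JW=\fm$, and hence equals $\fg$.

Thus at most one automorphism $\tau_p$ equals $-1$ on $Q_p$. This implies the uniqueness assertion. For $p\in L^\circ$, Proposition~\ref{prop-involution} provides such an automorphism. Since $L^\circ$ is dense and $\operatorname{Aut}(\fg)$ is compact, $\tau_p$ exists for every $p\in L$ and is an involution.

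The map $p\mapsto\tau_p$ is smooth. To see this, choose iterated brackets of functions $v$ and $dv(x)$, with $v$ parallel and $x$ a smooth vector field, that form a basis of $\fg$ at a given point. They form a basis at nearby points, and $\tau$ acts on them by fixed signs.

For $x\in T_pL$, write the derivation $d\tau(x)\circ\tau$ as $\ad\xi(x)$. Differentiating $\tau v=-v$ and using $\tau\,dv=-dv$, we obtain $\xi(x)\in\fz$. The exterior derivative of $(\tau+1)dv_0=0$ gives
\[
[\xi(x),dv_0(y)]=[\xi(y),dv_0(x)].
\]
Take $\fm$-components and cancel $\ad v_0$. This yields
\[
[\xi(x),\theta y]=[\xi(y),\theta x].
\]
By Lemma~\ref{lem-first}, $T_pL$ is spanned by vectors $x$ with $\theta x\in\fm_\ell$ for some line $\ell$. For such an $x$ and for $y\in V_{\ell'}$ with $\ell'\ne\ell$, the two sides lie in $\fm_{\ell'}$ and $\fm_\ell$, so both vanish. Hence $\xi(x)$ commutes with $\theta(V_{\ell'})\oplus J\theta(V_{\ell'})=\fm_{\ell'}$ for all $\ell'\ne\ell$. Lemma~\ref{lem-generate} gives $\xi(x)=0$. As $L$ is connected, $\tau$ is constant.
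\end{proof}

\begin{proof}[Proof of Theorem~A]
Part (1) and the converse have already been proved. A Killing field is tangent to $L$ exactly when it is orthogonal in $\fg$ to every $\nu_pL$. The fixed algebra of an involution is therefore tangent to $L$ exactly when the involution equals $-1$ on all normal spaces. So (2) is Proposition~\ref{prop-constant}.

Let $H$ be the corresponding group, and suppose that $X\in\fh$ vanishes at $p\in L$. Its flow preserves the germ of $L$ at $p$, so $\ad X$ preserves $\nu_pL$. Since $\ip{[X,v]}{w}=\ip{X}{[v,w]}=0$ for $v,w\in\nu_pL$, the element $X$ commutes with $\nu_pL$. Thus $X$ vanishes on the section through $p$. It follows that $p$ is regular whenever its section contains a regular point. The sections through any nonempty open subset of $L$ cover an open subset of $M$. Hence the regular points are dense in $L$, and they clearly form an open set.

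Near a regular point, the vertical distribution of $\varpi$ is tangent to $L$. So $L$ is locally $\varpi^{-1}(N)$ for a submanifold $N\subset\fb$. Its normal bundle is flat by Section~\ref{sub-hermann}. This proves (3).
\end{proof}

\subsection{Constant focal distances}

We say that $L$ has \emph{constant focal distances} if, for every local parallel normal field $v$, the set of focal times of $L$ along $t\mapsto\exp_p(tv)$ is locally independent of $p$. Since the sections are flat, these times are the zeros of the Jacobian determinant of the endpoint map $p\mapsto\exp_p(tv)$, computed in parallel frames.

If $L$ is isoparametric, this determinant is independent of $p$ for small $t$ \cite[Corollary 2.6]{HLO06}. It is real analytic in $t$, so it is independent of $p$ for all $t$. Thus isoparametric submanifolds have constant focal distances. So do the regular leaves of a polar foliation on $M$, because their endpoint maps have constant rank \cite{Ale04}. Theorem~B is therefore contained in the following statement.

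\begin{proposition}\label{prop-orbit}
If $L$ has constant focal distances or $\codim L\geq\rk M$, then $L$ is an open subset of a regular $H$-orbit.
\end{proposition}

\begin{proof}
Let $p\in L$ be regular, and write $L=\varpi^{-1}(N)$ near $p$, with $N\subset\fb$ connected and $0\in N$. We claim that $N$ is a point. Since $\codim L\leq\dim\fb\leq\rk M$, this is clear when $\codim L\geq\rk M$.

Assume that the focal distances are constant. The normal space of $N$ at $0$ is $\fa=\nu_pL$. Let $v\colon N\to\fb$ be the parallel normal field with $v(0)=v_0$. Its lift to $L$ is parallel, and the associated normal geodesics through the points $\exp(b)p$, $b\in N$, are $t\mapsto\exp(b+tv(b))p$.

Let $\mu$ be a weight of $\fb$ on $\fg^\C$ that does not vanish on $\fa$. Then $\mu(v_0)\ne0$. Both $\sigma=\sigma_p$ and $\tau$ equal $-1$ on $\fb$, so the unitary map $\sigma\tau$ preserves the weight space of $\mu$. Choose $X\ne0$ in this space with $\sigma\tau X=e^{2i\varphi}X$, where $\varphi\in\R$. The involution at the point $\exp(b)p$, $b\in\fb$, is $e^{2\ad b}\sigma$. It maps $Y=X+\tau X\in\fh^\C$ to
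\[
e^{2i(\varphi+\mu(b))}X+e^{-2i(\varphi+\mu(b))}\tau X.
\]
The complex Killing field $Y$ therefore vanishes at $\exp(b)p$ exactly when $\varphi+\mu(b)\in\pi\mathbb Z$.

The real and imaginary parts of $Y$ are tangent to $L$, so they restrict to $L$-Jacobi fields along normal geodesics. For $b\in N$ near $0$ and all large integers $j$, the numbers
\[
t_j(b)=\frac{j\pi-\varphi-\mu(b)}{\mu(v(b))}
\]
are consequently focal times. They depend continuously on $b$ and lie in a fixed discrete set, so they are constant. Comparing two values of $j$ shows that $\mu(v(b))$, and then $\mu(b)$, is constant. Thus $T_0N$ commutes with the weight spaces of all such $\mu$. These span $\fm^\C$, so $T_0N=0$ by Lemma~\ref{lem-generate}. This proves the claim.

We have shown that $T_pL=T_p(Hp)$ on a dense subset of $L$. Every smooth $H$-invariant function is therefore constant on $L$. As $H$ is compact, these functions separate orbits. Hence $L$ lies in a single orbit, which is regular and has the same dimension as $L$.
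\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-foliations}]
In (1), each leaf has an involution by Theorem~A. Nearby leaves are locally parallel submanifolds of a given leaf $L$, and the normal space at $\exp_p(v)$ is $e^{\ad v}\nu_pL=\nu_pL$ as a subspace of $\fg$. By uniqueness, the involution is locally constant, and hence constant.

In (2), a regular leaf is complete and has constant focal distances. By Proposition~\ref{prop-orbit}, it is a regular orbit of a Hermann action. On a compact simply connected manifold, a polar foliation consists of the endpoint images of the parallel normal fields along any one regular leaf \cite[arXiv version, Theorem 1.4 and Corollary 2.2(b)]{AT06}. The two foliations therefore coincide.
\end{proof}

\begin{remark}\label{rem-sharp}
The bounds on codimension and rank in Theorem~A cannot be lowered. Every hypersurface is polar, and so is every curve in a sphere. Flatness of the normal bundle is needed, since the totally geodesic quadric $Q_{m-1}\subset Q_m$, $m\geq3$, has nonabelian Lie triple systems as normal spaces. On irreducible spaces of noncompact type and higher rank there are polar foliations that are not hyperpolar \cite{BDT10}.

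Theorem~B is also sharp. If $2\leq k<\rk M$, take a submanifold of codimension $k$ with flat normal bundle in the interior of the orbit space of the isotropy action. Its preimage is polar, and by Theorem~A(2) it is not an open part of a Hermann orbit. For reducible $M$, Theorem~C separates the curved factors of the sections, but we do not classify the hyperpolar factor $L_0$.
\end{remark}

\end{document}
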